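# Online Convex Optimization with Time-Varying Coupled Constraints: Optimal Competitive Ratios on Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** A network of $n$ agents minimizes time-varying convex costs subject to $m$ time-varying coupled convex constraints. The constraints are enforced exactly by dividing each resource into local shares, and moving a share costs its size times the distance it travels. We determine how much an online algorithm must lose against the best sequence of decisions in hindsight. For one coupled constraint, we give an algorithm with competitive ratio $\mathcal O(\log^2 n)$ on every network. This order is optimal, and the best earlier bound that we know for general networks is $n$. The ratio does not depend on the horizon, the local dimensions, the edge lengths or any regularity constant, and Slater's condition is not needed. The algorithm draws one random price per agent at the start and then follows the perturbed offline optimum. It also solves the metric allocation problem of Bansal and Coester on arbitrary metrics, and it is $\mathcal O(\log^2 n)$-competitive for the $k$-taxi problem. For $m\ge2$ constraints, we show that the optimal ratio is $\Theta(mn)$ on every network.

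## I. Introduction

Let $n\ge2$ agents sit at the nodes of a connected undirected network with positive edge lengths, and let $d$ be its shortest-path metric. In round $t=1,2,\dots$, agent $i$ has a compact convex set $X_{i,t}$ of any finite dimension, a cost $f_{i,t}:X_{i,t}\to[0,\infty)$ and a constraint function $g_{i,t}:X_{i,t}\to\mathbb R^m$. These functions are continuous and convex. The joint problem in round $t$, assumed feasible, is

$$
\min_{x_{i,t}\in X_{i,t}}\ \sum_{i=1}^n f_{i,t}(x_{i,t})\qquad\text{subject to}\qquad \sum_{i=1}^n g_{i,t}(x_{i,t})\le \mathbf 0_m. \tag{1}
$$

This is the problem studied by Yi, Li, Xie and Johansson [1], with their regularizers merged into the costs.

The coupled constraint holds if and only if there are *shares* $s_{i,t}\in\mathbb R^m$ such that

$$
g_{i,t}(x_{i,t})\le s_{i,t}\quad\text{for all } i,\qquad \sum_{i=1}^n s_{i,t}=\mathbf 0_m. \tag{2}
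$$

Once the shares are fixed, the agents can decide independently without violating the constraint. The work of coordination lies in moving shares. Let $\|s_t-s_{t-1}\|_d$ be the least cost of turning $s_{t-1}$ into $s_t$, when carrying one unit of a resource from $i$ to $j$ costs $d(i,j)$. We take $s_0=0$, since any other initial division can be absorbed into the $g_{i,t}$. Over $T$ rounds, the *service cost* and the *transfer cost* are

$$
C=\sum_{t=1}^T\sum_{i=1}^n f_{i,t}(x_{i,t}),\qquad M=\sum_{t=1}^T\|s_t-s_{t-1}\|_d .
$$

An online algorithm sees the data of round $t$ and then chooses decisions and shares satisfying (2). It knows neither $T$ nor the later data. Let $\mathrm{OPT}$ be the least value of $C+M$ in hindsight. The algorithm is *$\rho$-competitive* if, for some constant $b_0$ and every input sequence,

$$
\mathbb E[C+M]\le\rho\,\mathrm{OPT}+b_0 .
$$

It is *strictly* $\rho$-competitive if $b_0=0$. We write $\rho^*(d,m)$ for the infimum of the achievable ratios.

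This paper asks whether coordination through a few shared constraints scales to large networks, that is, how $\rho^*(d,m)$ grows with $n$.

### A. Motivating Example

Suppose that $n$ sites share a supply of power. Site $i$ chooses an operating point $x_{i,t}$, and $g_{i,t}(x_{i,t})$ is its consumption minus its local generation. Its share is the net import reserved for it. Reassigning a reservation to a distant site costs more than reassigning it to a neighbor.

The obvious policies fail even with two sites at distance one. Take $X_{i,t}=[0,1]$ and $g_{i,t}(x)=x-1/2$. In each round, one site has cost $\varepsilon(1-x)$ and the other has cost zero. If the costly site alternates, solving (1) afresh pays about $1$ per round in transfers, whereas keeping the initial shares pays $\varepsilon/2$. If the costly site never changes, keeping the initial shares pays $\varepsilon/2$ forever, whereas a single transfer costs $1/2$. An algorithm must decide when a transfer is worthwhile and, on a large network, where the resource should come from.

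### B. Literature Review

One line of work measures regret and accumulated constraint violation. The distributed primal-dual method of [1] makes both sublinear when the optimal sequence varies slowly, with constants polynomial in $n$. Sharper violation bounds were later obtained in centralized [2], [3] and distributed [4] settings. These methods decide before seeing the current functions, tolerate violations and do not pay for moving. Our protocol differs in all three respects, so our bounds complement theirs.

A second line of work is convex body and convex function chasing, begun by Friedman and Linial [5]. Steiner point methods [6]–[8] give ratio $D+1$ for convex functions in any $D$-dimensional normed space [8]. Christianson [9] recently proved a linear lower bound in every norm. Applied to our problem, [8] gives $\rho^*(d,m)\le(n-1)m+1$. Smaller ratios are known under curvature or growth conditions [10], [11], and for packing and covering constraints that may be violated by a multiplicative factor [12].

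The closest work is by Bansal and Coester [13]. In their *metric allocation problem*, a divisible resource is moved over an $n$-point metric space in response to convex costs at individual points. They obtained ratio $\mathcal O(\log n)$ on weighted stars, and showed that nonconvex costs force a linear ratio. To our knowledge, a polylogarithmic ratio for convex costs on general metrics has remained open.

The special case of linear costs is the metrical task system problem [14]. Its randomized ratio is $\mathcal O(\log^2n)$ [15], [16], and this is optimal by Bubeck, Coester and Rabani [17]. Another special case is the $k$-taxi problem [18]. The best polylogarithmic bound that we know for it is $\mathcal O(\log^3\Delta\,\log^2(nk\Delta))$ [19], where $\Delta$ is the ratio of the largest to the smallest distance.

### C. Main Contributions

1) For $m=1$, we give a strictly $\mathcal O(\log^2n)$-competitive algorithm on every network (Theorems 1 and 2). Some networks require $\Omega(\log^2n)$, and all require $\Omega(\log n)$. The upper bound holds for arbitrary nonnegative closed convex costs on the individual shares, so it determines the worst-case order of the metric allocation problem.

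2) The algorithm separates the two costs. For any $\varepsilon>0$, it can be tuned to pay at most $1+\varepsilon$ times a comparator's service cost plus $\mathcal O((1+1/\varepsilon)\log^2n)$ times its transfer cost. This yields a dynamic regret bound with no constraint violation (Corollary 1).

3) For $m\ge2$, the optimal ratio is $\Theta(mn)$ on every network (Theorem 3). This follows from [8] and a reduction from [9]. A second coupled constraint therefore makes the ratio linear in $n$.

4) With integer data, the algorithm keeps the shares integral. This gives the optimal order $\mathcal O(\log^2n)$, as a function of $n$, for the $k$-taxi problem (Corollary 3).

The upper bound draws on several existing ideas. Following a perturbed optimum is classical [20]. Averaging tilted minimizers of a work function and integrating by parts is Sellke's functional Steiner point method [8]. The exchange argument in Lemma 2 is the substitutes property of network flows [21], [22], which is related to the quasiconvexity lemma of [23]. Choosing scales by the cardinality of balls comes from metric embedding theory [24], [25].

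There are two new steps. The first is to observe that, for one constraint, the perturbation needs to be smooth in only $n$ directions, one per agent. The second is to construct such a perturbation on every metric space (Lemma 1). Table I compares the results.

**Table I. Competitive ratios with exact feasibility.**

| Reference | Costs | Network | Ratio |
|---|---|---|---|
| [8] | convex, any $m$ | any | at most $(n-1)m+1$ |
| [13] | convex, $m=1$ | weighted star | $\mathcal O(\log n)$ |
| [15]–[17] | linear on a simplex | worst case | $\Theta(\log^2n)$ |
| This paper | convex, $m=1$ | any | $\mathcal O(\log^2n)$, tight in the worst case |
| This paper | convex, $m\ge2$ | any | $\Theta(mn)$ |

### D. Outline

Section II collects preliminaries, and Section III describes the algorithm. Section IV states the main results. Section V treats two special cases, and Section VI concludes. The longer proofs are in the Appendix.

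**Notation.** We write $[n]=\{1,\dots,n\}$ and $[a]_+=\max\{a,0\}$, and $\log$ is the natural logarithm. Vector inequalities and $[\cdot]_+$ act componentwise. The vector $e_i$ is the $i$th unit vector. An unmarked norm is a Hilbert space norm. A convex function is *closed* if it is lower semicontinuous.

## II. Preliminaries

### A. The Transport Norm

Let $H=\{s\in\mathbb R^n:\sum_is_i=0\}$. For $s\in H$, define

$$
\|s\|_d=\min\sum_{i<j}d(i,j)\,|\phi_{ij}|,
$$

where the minimum is over signed flows $\phi_{ij}$ from $i$ to $j$ whose net inflow at every node $i$ is $s_i$. This is a norm. It equals the optimal transport cost between any two nonnegative measures whose difference is $s$. If $|v_i-v_j|\le L\,d(i,j)$ for all $i,j$, then

$$
|\langle v,s\rangle|\le L\|s\|_d. \tag{3}
$$

On $H^m$, the norm $\|\cdot\|_d$ is the sum of the norms of the $m$ components.

### B. Reduced Costs

Define

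$$
c_{i,t}(s)=\min\{f_{i,t}(x):x\in X_{i,t},\ g_{i,t}(x)\le s\}, \tag{4}
$$

with value $+\infty$ if there is no such $x$. By compactness and convexity, $c_{i,t}$ is closed and convex, and the minimum is attained when it is finite. Put $c_t(s)=\sum_ic_{i,t}(s_i)$. For a sequence of shares $\boldsymbol y=(y_1,\dots,y_T)$ with $y_0=0$, write

$$
C(\boldsymbol y)=\sum_{t=1}^Tc_t(y_t),\qquad M(\boldsymbol y)=\sum_{t=1}^T\|y_t-y_{t-1}\|_d.
$$

Then $\mathrm{OPT}=\min_{\boldsymbol y}\,[C(\boldsymbol y)+M(\boldsymbol y)]$. For $m=1$, our upper bound uses only the following consequence of the model.

**Assumption 1.** Each $c_{i,t}:\mathbb R\to[0,\infty]$ is closed and convex, and each $c_t$ is finite at some point of $H$.

Assumption 1 does not require monotonicity. After translation by the initial allocation, it also covers the metric allocation problem, with nonnegativity of the allocation imposed through infinite costs.

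### C. Circulations

A *circulation* on a directed graph assigns a real number to each arc and conserves flow at every node. We use the conformal decomposition theorem [26]: every circulation $\Delta$ is a finite sum of flows around simple cycles, each of which has the same sign as $\Delta$ on every arc that it uses. A cycle may traverse an arc in either direction.

### D. Known Bounds

In convex body chasing, an algorithm receives nonempty compact convex sets one at a time, must enter each, and pays its movement. In a metrical task system, it occupies one of $n$ states and, after seeing a nonnegative cost vector, pays its movement plus the cost of its new state. The following facts are used only for the lower bounds and for $m\ge2$.

**Fact 1** ([8, Theorem 1.1]). In every $D$-dimensional normed space, there is a strictly $(D+1)$-competitive algorithm for service plus movement cost, when the service costs are finite nonnegative convex functions.

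**Fact 2** ([9]). There is an absolute constant $c_0>0$ such that convex body chasing has competitive ratio at least $c_0D$ in every $D$-dimensional normed space.

**Fact 3** ([17]). The randomized competitive ratio of metrical task systems is $\Omega(\log n)$ on every $n$-point metric space. There are $n$-point metric spaces on which it is $\Omega(\log^2n)$, and on which the same bound holds for the $(n-1)$-server problem.

## III. The Perturbed Leader Algorithm

Throughout this section, $m=1$. The random prices are generated from a geometric representation of the network.

**Definition 1.** Vectors $(\alpha_i,\beta_i)_{i\in[n]}$ in a real Hilbert space form an *$A$-exposing system* for $d$ if the $\beta_i$ are affinely independent and, for all $i,j$,

$$
\|\beta_i-\beta_j\|\le d(i,j),\qquad\|\alpha_j\|\le A,\qquad\langle\alpha_j,\beta_i-\beta_j\rangle\ge d(i,j). \tag{5}
$$

Thus one linear functional $\alpha_j$ separates $\beta_j$ from all the other points at once, by margins at least equal to their distances from $j$.

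Let $E=\operatorname{span}\{\beta_i-\beta_1:i\in[n]\}$, which has dimension $n-1$. Projecting the $\alpha_j$ onto $E$ preserves (5), so we assume $\alpha_j\in E$. Define

$$
N(\zeta)=\max_{i\ne j}\frac{\langle\zeta,\beta_i-\beta_j\rangle}{d(i,j)},\qquad \sigma=\frac1{8\sqrt{\log n}},\qquad \chi(\zeta)=[1-2\sigma N(\zeta)]_+ .
$$

The function $N$ is a norm on $E$, and $N(\zeta)\le\|\zeta\|$.

**Algorithm 1: Perturbed Leader with Network Prices**

1. **Input:** an exposing system for $d$ and a parameter $\lambda>0$.
2. **Initialize:** draw a standard Gaussian vector $\zeta\in E$ and accept it with probability $\chi(\zeta)$. Repeat until a draw is accepted. Give agent $i$ the price $v_i=\lambda\sigma\langle\zeta,\beta_i\rangle$.
3. **In round $t$:** with $y_0=0$, solve
$$
\min_{y_1,\dots,y_t\in H}\ \sum_{\tau=1}^t\Big(c_\tau(y_\tau)+\lambda\|y_\tau-y_{\tau-1}\|_d\Big)-\langle v,y_t\rangle. \tag{6}
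$$
4. Set $s_t$ to the last point $y_t$ of a minimizer. Each agent $i$ chooses $x_{i,t}$ attaining (4) at $s=s_{i,t}$.

**Remark 1.** The prices are drawn once and never updated. The analysis shows that each draw is accepted with probability at least $1/2$, that (6) has a minimizer, and that its last point is almost surely unique. The *averaged algorithm*, which uses the shares $\mathbb E[s_t]$, is deterministic.

**Remark 2.** Problem (6) is a circulation problem with separable convex costs on $t$ copies of the network. Agent $i$'s functions enter only through its own arcs. The problem grows with $t$, and we do not bound the communication or memory needed to solve it.

## IV. Competitive Ratio Bounds

### A. Preliminary Results

The first lemma is the geometric part of the argument.

**Lemma 1.** Every metric on $n\ge2$ points has an explicit $A$-exposing system with $A\le1221\lceil\log_2n\rceil$.

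*Proof.* See Appendix A. ∎

The second lemma describes how the minimizer responds to a new monotone cost at one agent.

**Lemma 2.** Consider a problem of the form (6), in which every $c_\tau$ is a sum of nonnegative closed convex functions of single coordinates. Form a second problem by adding $\psi(y_{j,t})$ to the objective, where $\psi:\mathbb R\to[0,\infty]$ is closed and convex. Suppose that both problems attain finite minima, and that their minimizers have unique last points $s$ and $s'$, respectively.

If $\psi$ is nonincreasing, then $s'_j\ge s_j$ and $s'_i\le s_i$ for every $i\ne j$. If $\psi$ is nondecreasing, all these inequalities are reversed.

*Proof.* See Appendix B. ∎

All the resource therefore moves toward $j$, or all of it moves away from $j$. The cost of such a move is bounded by a linear function of the move, and this gives the third lemma.

**Lemma 3.** Under Assumption 1, run Algorithm 1 with an $A$-exposing system, and let $\Gamma\ge38A\log n$. For every $T$ and every comparator $\boldsymbol y\in H^T$,

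$$
\mathbb E[C]\le C(\boldsymbol y)+\lambda M(\boldsymbol y),\qquad 
\mathbb E[M]\le\frac\Gamma\lambda\big(C(\boldsymbol y)+\lambda M(\boldsymbol y)\big). \tag{7}
$$

The averaged algorithm satisfies the same bounds without expectations.

*Proof.* See Appendix C. ∎

### B. One Coupled Constraint

Put $\Gamma_n=46398\,\lceil\log_2n\rceil\log n$. We have not optimized the constant.

**Theorem 1.** Let $m=1$ and let Assumption 1 hold. On every network, Algorithm 1 with the system of Lemma 1 satisfies (7) with $\Gamma=\Gamma_n$. In particular:

1. With $\lambda=1$, it is strictly $(1+\Gamma_n)$-competitive.
2. With $\lambda=\Gamma_n/\varepsilon$, where $\varepsilon>0$, every comparator $\boldsymbol y$ satisfies
$$
\mathbb E[C+M]\le(1+\varepsilon)\,C(\boldsymbol y)+(1+1/\varepsilon)\,\Gamma_n\,M(\boldsymbol y).
$$

The deterministic averaged algorithm has the same guarantees. Applied to (1), both algorithms satisfy the coupled constraint in every round.

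*Proof.* Combine Lemmas 1 and 3, and add the two inequalities in (7). The reduced costs at the chosen shares are finite, so (2) holds. ∎

Bounds that separate service from movement in this way were known for task systems [15]. The next theorem shows that the order of $\Gamma_n$ cannot be improved.

**Theorem 2.** There are absolute constants $c_1,c_2>0$ such that every network on $n\ge2$ agents satisfies

$$
c_1\log n\le\rho^*(d,1)\le c_2\log^2n.
$$

Moreover, $\sup_d\rho^*(d,1)=\Theta(\log^2n)$, where the supremum is over networks on $n$ agents.

*Proof.* See Appendix D. ∎

Theorem 1 also gives a dynamic regret bound, with the algorithm's own transfers included in its loss.

**Corollary 1.** Fix $\bar C,\bar M>0$ and take $\lambda=\sqrt{\Gamma_n\bar C/\bar M}$. Every comparator with $C(\boldsymbol y)\le\bar C$ and $M(\boldsymbol y)\le\bar M$ satisfies

$$
\mathbb E[C+M]-C(\boldsymbol y)\le2\sqrt{\Gamma_n\bar C\bar M}+\Gamma_n\bar M.
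$$

*Proof.* By (7), the left side is at most $\lambda\bar M+\Gamma_n\bar C/\lambda+\Gamma_n\bar M$. ∎

**Remark 3.** With bounded costs, one can take $\bar C=\mathcal O(T)$. The regret is then sublinear whenever $\bar M=o(T)$. This parallels the condition on accumulated variation in [1], with variation measured on the shares.

**Remark 4.** Suppose that the shares must be fixed before $c_t$ is revealed, and that every $c_t$ is finite and $G$-Lipschitz on $(H,\|\cdot\|_d)$. Using $s_{t-1}$ in round $t$ adds at most $GM$ to the service cost. The ratio is then at most $1+(1+G)\Gamma_n$.

### C. Several Coupled Constraints

The polylogarithmic bound does not extend to a second constraint on any network.

**Theorem 3.** For every network on $n\ge2$ agents and every $m\ge2$,

$$
c_0(n-1)(m-1)\le\rho^*(d,m)\le(n-1)m+1,
$$

where $c_0$ is the constant in Fact 2. The lower bound holds with zero costs and affine constraint functions.

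*Proof.* See Appendix E. ∎

**Remark 5.** With two resources, each agent can make its need for the second depend on its holding of the first. Together, the agents can impose an arbitrary linear inequality on the allocation of the first resource. Very small amounts of the second resource suffice, so moving it costs almost nothing. This is the mechanism behind the lower bound.

## V. Two Special Cases

### A. Weighted Stars

Let $d(i,j)=w_i+w_j$ for $i\ne j$, where $w_i\ge0$ and at most one weight is zero. The vectors

$$
\beta_i=\tfrac1{\sqrt2}(w_i,\ w_ie_i),\qquad\alpha_j=\sqrt2\,(1,\ -2e_j)
$$

satisfy (5) with $A=\sqrt{10}$, and the $\beta_i$ are affinely independent. Lemma 3 therefore recovers the bound of [13].

**Corollary 2.** On weighted stars, Algorithm 1 with this system and $\lambda=1$ is $\mathcal O(\log n)$-competitive.

### B. Indivisible Resources

Suppose that each $c_{i,t}$ is the linear interpolation of its values at the integers, and that the finite endpoints of its domain are integers. Then $s_t$ is almost surely integral.

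To see this, take an optimal circulation for (6), as described in Appendix B. Restrict the flow on each arc to the interval between its floor and its ceiling. The objective is affine on the resulting polytope, whose vertices are integral by total unimodularity. Thus (6) has an integral minimizer, and the last point of a minimizer is almost surely unique.

In the (hard) $k$-taxi problem, $k$ taxis occupy points of a metric space. Request $t$ specifies a source $a_t$ and a destination $b_t$. A taxi must reach $a_t$ and is then carried to $b_t$. Only the distance traveled without a passenger is charged.

**Corollary 3.** On every $n$-point metric space and for every $k\ge1$, there is a randomized strictly $\Gamma_n$-competitive algorithm for the $k$-taxi problem. No bound $o(\log^2n)$ holds for all $k$ and all $n$-point spaces.

*Proof.* Let $R_1\in\mathbb Z_+^n$ be the initial configuration, and put $R_{t+1}=R_t+e_{b_t}-e_{a_t}$. Write the configuration just before ride $t$ as $R_t+s_t$, with $s_t\in H\cap\mathbb Z^n$. The ride is possible exactly when $R_t+s_t\ge e_{a_t}$. The least empty travel needed before it is $\|s_t-s_{t-1}\|_d$.

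Let $c_{i,t}$ be zero where the $i$th of these inequalities holds and $+\infty$ elsewhere. Algorithm 1 produces integral shares. Applying (7) to an optimal taxi schedule gives the upper bound. Requests with $a_t=b_t$ form the $k$-server problem, so Fact 3 gives the lower bound. ∎

## VI. Conclusion

When time-varying coupled constraints are enforced by moving shares over a network, the optimal worst-case competitive ratio is $\Theta(\log^2n)$ for one constraint and $\Theta(mn)$ for $m\ge2$ constraints. For one constraint, a single random price per agent suffices to attain it.

Two questions remain. We do not know whether the same ratio can be achieved with bounded memory and a bounded number of neighbor exchanges per round. We also do not determine the ratio of each individual network, which lies between orders $\log n$ and $\log^2n$.

## Appendix

### A. Proof of Lemma 1

**(i) Local profiles.** Let $K=\lceil\log_2n\rceil$, and write $B(i,r)$ for the closed ball of radius $r$ about $i$. For $k=0,\dots,K-1$, let $r_k(i)$ be the $(2^k+1)$th smallest of the numbers $d(i,z)$, $z\in[n]$, counted with multiplicity. Put $r_{-1}(i)=0$.

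Each $r_k$ is 1-Lipschitz. For $k\ge0$, the ball $B(i,r_k(i))$ has at least $2^k+1$ points, and at most $2^k$ points lie at distance strictly less than $r_k(i)$ from $i$. Define

$$
\theta_{k,z}(i)=[r_k(i)-d(i,z)]_+ .
$$

This is 2-Lipschitz in $i$. For fixed $k$ and $i$, it is nonzero for at most $2^k$ points $z$.

For $a,b\ge0$, let $\delta(a,b)=(a-b)^2/(a+b)$, with $\delta(0,0)=0$. We claim that

$$
Q(i,j):=\sum_{k=0}^{K-1}2^{-k}\sum_{z}\delta\big(\theta_{k,z}(i),\theta_{k,z}(j)\big)\ge\frac{d(i,j)}{56}. \tag{8}
$$

Fix $i\ne j$ and put $u=d(i,j)/4$. The balls $B(i,u)$ and $B(j,u)$ are disjoint, so they cannot both contain more than $2^{K-1}$ points. Hence there is a least $\ell\in\{0,\dots,K-1\}$ with $\max\{r_\ell(i),r_\ell(j)\}>u$. Since $Q$ is symmetric, we may assume $r_\ell(j)\ge r_\ell(i)$. Put

$$
r=r_{\ell-1}(j)\le u,\qquad R=r_\ell(j)>u.
$$

Consider first a level $k<\ell$. The ball $B(j,r_{k-1}(j))$ has at least $2^{k-1}$ points. Each point $z$ in it satisfies $\theta_{k,z}(i)=0$ and $\theta_{k,z}(j)\ge r_k(j)-r_{k-1}(j)$. Level $k$ therefore contributes at least $(r_k(j)-r_{k-1}(j))/2$ to $Q(i,j)$. These contributions sum to $r/2$.

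Now consider level $\ell$. The balls $B(i,u)$ and $B(j,u)$ together have at least $2^\ell+1$ points. For $\ell\ge1$ this follows from the minimality of $\ell$, and for $\ell=0$ they contain $i$ and $j$. Both balls lie in $B(j,5u)$, so $R\le5u$. For $z\in B(j,r)$,

$$
R-r\le\theta_{\ell,z}(j)\le5u,\qquad\theta_{\ell,z}(i)\le[R-4u+r]_+\le2u.
$$

The difference $\theta_{\ell,z}(j)-\theta_{\ell,z}(i)$ is thus at least $\min\{R-r,\ 4u-2r\}\ge u-r$, and the sum of the two terms is at most $7u$. There are at least $2^{\ell-1}$ such points $z$. Therefore

$$
Q(i,j)\ge\frac r2+\frac{(u-r)^2}{14u}\ge\frac u{14},
$$

which proves (8).

**(ii) A scalar factorization.** For $a\ge0$, define two elements of $L^2((0,\infty),d\xi/\xi)$ by

$$
p_a(\xi)=8(a\xi)^2e^{-a\xi},\qquad q_a(\xi)=a^2\xi\,e^{-a\xi}.
$$

Then $p_0=q_0=0$. For $a>0$ and $b\ge0$, direct integration gives

$$
\|p_a\|^2=24,\qquad\|q_a\|^2=\frac{a^2}4,\qquad\|\partial_aq_a\|^2=\frac38,\qquad\langle p_a,q_b\rangle=\frac{16a^2b^2}{(a+b)^3}.
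$$

In particular, $\|q_a-q_b\|^2\le\frac38(a-b)^2$ for all $a,b\ge0$.

Put $F(a,b)=b-\langle p_a,q_b\rangle$, so that $F(a,a)=-a$. If $a+b>0$, let $\kappa=4ab/(a+b)^2\in[0,1]$. Then

$$
F(a,b)-F(a,a)=(a+b)(1-\kappa^2)\ge(a+b)(1-\kappa)=\delta(a,b). \tag{9}
$$

The inequality between the two ends also holds when $a=b=0$.

**(iii) The vectors.** Take the orthogonal sum of one real coordinate for each $k$ and one copy of $L^2((0,\infty),d\xi/\xi)$ for each pair $(k,z)$. In this space, define

$$
\tilde\beta_i=\Big(\big(2^{-k}\textstyle\sum_z\theta_{k,z}(i)\big)_k,\ \big(2^{-k/2}q_{\theta_{k,z}(i)}\big)_{k,z}\Big),\qquad
\tilde\alpha_j=\Big((1)_k,\ \big(-2^{-k/2}p_{\theta_{k,z}(j)}\big)_{k,z}\Big).
$$

Then

$$
\langle\tilde\alpha_j,\tilde\beta_i\rangle=\sum_k2^{-k}\sum_zF\big(\theta_{k,z}(j),\theta_{k,z}(i)\big).
$$

By (8) and (9), $\langle\tilde\alpha_j,\tilde\beta_i-\tilde\beta_j\rangle\ge d(i,j)/56$.

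At level $k$, at most $2^k$ of the functions $p_{\theta_{k,z}(j)}$ are nonzero. Hence $\|\tilde\alpha_j\|^2\le25K$. Also, $\theta_{k,z}(i)$ and $\theta_{k,z}(j)$ differ for at most $2^{k+1}$ points $z$, and by at most $2d(i,j)$ at each. Hence

$$
\|\tilde\beta_i-\tilde\beta_j\|^2\le K(16+3)\,d(i,j)^2.
$$

Finally, $\theta_{0,z}(i)$ is nonzero exactly when $z=i$, so the $\tilde\beta_i$ are linearly independent. The vectors

$$
\beta_i=\frac{\tilde\beta_i}{\sqrt{19K}},\qquad\alpha_j=56\sqrt{19K}\,\tilde\alpha_j
$$

satisfy (5) with $A=280\sqrt{19}\,K\le1221K$. ∎

### B. Proof of Lemma 2

Build a directed graph with nodes $(i,\tau)$ for $i\in[n]$ and $\tau\in[t]$, and one further node $o$. It has three kinds of arcs.

- For $\tau<t$, an arc from $(i,\tau)$ to $(i,\tau+1)$ carries $y_{i,\tau}$ at cost $c_{i,\tau}(y_{i,\tau})$.
- A *terminal arc* from $(i,t)$ to $o$ carries $y_{i,t}$ at cost $c_{i,t}(y_{i,t})-v_iy_{i,t}$.
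- For $i<i'$, an arc from $(i,\tau)$ to $(i',\tau)$ carries a signed flow $\phi$ at cost $\lambda d(i,i')|\phi|$.

Let $J$ be the sum of the arc costs. Conservation at $(i,\tau)$ says that the net inflow on arcs of the third kind is $y_{i,\tau}-y_{i,\tau-1}$. By the definition of $\|\cdot\|_d$, the first problem is therefore the minimization of $J$ over circulations. The second minimizes $J'=J+\psi(y_{j,t})$.

Suppose that $\psi$ is nonincreasing. Let $\Phi$ and $\Phi'$ be optimal circulations for $J$ and $J'$. Decompose $\Phi'-\Phi$ conformally into simple cycles. Let $\Delta_1$ be the sum of the cycles that increase the flow on the $j$th terminal arc, and let $\Delta_2$ be the sum of the others.

On every arc, $\Delta_1$ and $\Delta_2$ do not have opposite signs. A convex function $\varphi$ of one variable satisfies

$$
\varphi(x+a)+\varphi(x+b)\le\varphi(x)+\varphi(x+a+b)\qquad\text{when }ab\ge0.
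$$

Summing over the arcs gives

$$
J(\Phi+\Delta_1)+J(\Phi+\Delta_2)\le J(\Phi)+J(\Phi')<\infty.
$$

Since $\Phi$ minimizes $J$, it follows that $J(\Phi+\Delta_1)\le J(\Phi')$.

The flow $\Delta_2$ is nonpositive on the $j$th terminal arc. Thus $\Phi+\Delta_1=\Phi'-\Delta_2$ carries at least as much on that arc as $\Phi'$ does. As $\psi$ is nonincreasing, $J'(\Phi+\Delta_1)\le J'(\Phi')$. Hence $\Phi+\Delta_1$ also minimizes $J'$. By uniqueness, its terminal flows are $s'$.

Every cycle in $\Delta_1$ is simple and passes through $o$. It therefore increases the $j$th terminal flow, decreases exactly one other terminal flow, and leaves the rest unchanged. This proves the claim.

If $\psi$ is nondecreasing, let $\Delta_1$ consist of the cycles that decrease the $j$th terminal flow, and argue in the same way. ∎

### C. Proof of Lemma 3

Fix the input sequence. We may assume $C(\boldsymbol y)<\infty$.

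**(i) The density of the perturbation.** The expected maximum of $L$ centered Gaussian variables, each of variance at most $a^2$, is at most $a\sqrt{2\log L}$. Let $\gamma$ be the standard Gaussian density on $E$. By (5),

$$
\int N\,\gamma\le2\sqrt{\log n},\qquad
\int\max_j|\langle\alpha_j,\zeta\rangle|\,\gamma\le A\sqrt{2\log(2n)}\le2A\sqrt{\log n}.
$$

The acceptance probability is therefore

$$
Z=\int\chi\,\gamma\ge1-2\sigma\int N\,\gamma\ge\tfrac12.
$$

The accepted vector has density $\mu=\chi\gamma/Z$. This density is even, Lipschitz, and supported on the compact set $\Omega_0=\{\sigma N\le1/2\}$.

Almost everywhere, $|\partial_{\alpha_j}\chi|\le2\sigma N(\alpha_j)\le2\sigma A$. Consequently, for all $j$ and almost all $\zeta$,

$$
|\partial_{\alpha_j}\mu(\zeta)|\le\omega(\zeta):=\frac{\gamma(\zeta)}Z\,\mathbf 1_{\Omega_0}(\zeta)\Big(\max_{i}|\langle\alpha_i,\zeta\rangle|+2\sigma A\Big). \tag{10}
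$$

The function $\omega$ is even and does not depend on $j$. Moreover,

$$
\frac1\sigma\int\omega\le A(32\log n+4)\le38A\log n\le\Gamma. \tag{11}
$$

**(ii) Adding monotone costs one at a time.** Each $c_{i,t}$ is the sum of a nonincreasing and a nondecreasing function, both nonnegative, closed and convex. If $c_{i,t}$ is monotone, take the other function to be zero. Otherwise it has a minimizer $a$, and we take

$$
c_{i,t}(\min\{s,a\})\qquad\text{and}\qquad c_{i,t}(\max\{s,a\})-c_{i,t}(a).
$$

Thus $c_t$ is a sum of $2n$ monotone pieces, each depending on one coordinate. Order them arbitrarily.

For $l=0,\dots,2n$, let $V_{t,l}(\zeta)$ be the value of (6) when $c_t$ is replaced by its first $l$ pieces. Write $V_t=V_{t,2n}$ and $V_0=0$.

On the open set $\Omega=\{\sigma N<1\}$, (3) gives

$$
|\langle v,s\rangle|\le\lambda\sigma N(\zeta)\|s\|_d,\qquad\text{with }\sigma N(\zeta)<1. \tag{12}
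$$

Each objective is therefore coercive. It is also closed and somewhere finite, so its minimum is finite and attained. As a minimum of affine functions of $\zeta$, the function $V_{t,l}$ is concave on $\Omega$. Hence it is Lipschitz on a neighborhood of $\Omega_0$ and differentiable almost everywhere.

If $s$ is the last point of a minimizer, then $-\lambda\sigma\sum_is_i\beta_i$ is a supergradient of $V_{t,l}$. The map $s\mapsto\sum_is_i\beta_i$ is injective on $H$, by affine independence. At every point of differentiability, the last point is therefore unique. Calling it $s^{t,l}$, we have

$$
\nabla V_{t,l}=-\lambda\sigma\sum_is^{t,l}_i\beta_i. \tag{13}
$$

When $l=0$, (12) forces every minimizer to have $y_t=y_{t-1}$. Hence, almost everywhere on $\Omega_0$,

$$
V_{t,0}=V_{t-1},\qquad s^{t,0}=s_{t-1},\qquad s^{t,2n}=s_t.
$$

Finally, evaluating (6) at the comparator gives

$$
V_T(\zeta)\le C(\boldsymbol y)+\lambda M(\boldsymbol y)-\langle v,y_T\rangle. \tag{14}
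$$

The last term is linear in $\zeta$, so it integrates to zero against both $\mu$ and $\omega$.

**(iii) Service cost.** Evaluate the objective that defines $V_{t,0}$ at a minimizer for $V_t$. This gives $V_{t-1}\le V_t-c_t(s_t)$. Summing over $t$ yields $C\le V_T(\zeta)$. Integrating (14) against $\mu$ proves the first inequality in (7).

**(iv) Transfer cost.** Suppose that piece $l$ of round $t$ belongs to agent $j$. Write

$$
s=s^{t,l-1},\qquad s'=s^{t,l},\qquad h=V_{t,l}-V_{t,l-1}.
$$

The piece is nonnegative, so $h\ge0$. If the piece is nonincreasing, Lemma 2 gives $s_i-s'_i\ge0$ for all $i\ne j$. Send these amounts directly to $j$. Using (5), then $\sum_i(s_i-s'_i)=0$, and then (13), we obtain

$$
\begin{aligned}
\|s'-s\|_d&\le\sum_{i\ne j}d(i,j)(s_i-s'_i)\\
&\le\sum_i\langle\alpha_j,\beta_i-\beta_j\rangle(s_i-s'_i)\\
&=\Big\langle\alpha_j,\sum_i(s_i-s'_i)\beta_i\Big\rangle=\frac{\partial_{\alpha_j}h}{\lambda\sigma}.
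\end{aligned}
$$

If the piece is nondecreasing, the same argument gives the bound $-\partial_{\alpha_j}h/(\lambda\sigma)$. The sign depends on the piece and not on $\zeta$.

The function $h$ is Lipschitz near $\Omega_0$, and $\mu$ is Lipschitz with support in $\Omega_0$. Integration by parts, (10) and $h\ge0$ give

$$
\mathbb E\|s'-s\|_d\le\frac1{\lambda\sigma}\Big|\int h\,\partial_{\alpha_j}\mu\Big|\le\frac1{\lambda\sigma}\int h\,\omega.
$$

Now sum over all pieces and all rounds. The weight $\omega$ is the same for every piece, so the functions $h$ telescope to $V_T$. The triangle inequality, (14) and (11) yield

$$
\mathbb E[M]\le\frac1{\lambda\sigma}\int V_T\,\omega\le\frac\Gamma\lambda\big(C(\boldsymbol y)+\lambda M(\boldsymbol y)\big).
$$

**(v) Averaging.** By (13), $s_t$ is essentially bounded on $\Omega_0$. Its mean depends only on the first $t$ rounds. Jensen's inequality, applied to the closed convex functions $c_t$ and to the norm, shows that the averaged algorithm has costs at most $\mathbb E[C]$ and $\mathbb E[M]$. ∎

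### D. Proof of Theorem 2

Theorem 1 gives the upper bound. By Fact 3, it remains to turn a $\rho$-competitive algorithm for our problem into a randomized $\rho$-competitive algorithm for the metrical task system on $([n],d)$. Every finite metric is the shortest-path metric of a network. We may assume that the given algorithm is deterministic, because averaging its decisions and shares preserves (2) and does not increase its cost.

Let the task system start at $i_0$ and receive cost vectors $\ell_t\in[0,\infty)^n$. Set

$$
X_{i,t}=[0,1],\qquad f_{i,t}(x)=\ell_{i,t}x,\qquad g_{i,t}(x)=(e_{i_0})_i-x.
$$

A sequence of states $i_t$ gives feasible decisions $x_t=e_{i_t}$ and shares $s_t=e_{i_0}-e_{i_t}$ with the same total cost. Hence $\mathrm{OPT}$ is at most the optimum of the task system.

For the algorithm's shares, put $p_t=e_{i_0}-s_t$. Then $\sum_ip_{i,t}=1$ and $[p_t]_+\le x_t$, but $p_t$ may have negative entries. We construct probability vectors $q_t$ online, starting from $q_0=p_0=e_{i_0}$.

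Take an optimal transport plan from $q_{t-1}+[-p_t]_+$ to $[p_t]_+$. Its cost is $\|p_t-q_{t-1}\|_d$. Split it into a part leaving $q_{t-1}$ and a part leaving $[-p_t]_+$. Let $q_t$ be the image of the first part, and let $m_t$ be that part's cost. Then $0\le q_t\le x_t$. The second part carries $[-p_t]_+$ to $[p_t]_+-q_t$, so it costs at least $\|p_t-q_t\|_d$. Therefore

$$
m_t+\|p_t-q_t\|_d\le\|p_t-q_{t-1}\|_d\le\|s_t-s_{t-1}\|_d+\|p_{t-1}-q_{t-1}\|_d.
$$

Summing gives $\sum_tm_t\le M$.

Let a random state move according to the first part of each plan. Its law in round $t$ is $q_t$. Its expected movement is at most $M$, and its expected service cost is $\sum_t\langle\ell_t,q_t\rangle\le C$. This is the required algorithm. ∎

### E. Proof of Theorem 3

**(i) Upper bound.** The space $H^m$ has dimension $(n-1)m$. Apply Fact 1 to the finite convex functions

$$
\tilde c_t(s)=\min_{s'\in H^m}\{c_t(s')+2\|s-s'\|_d\}.
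$$

Since $\tilde c_t\le c_t$, the offline optimum does not increase. When that algorithm chooses $s$, use a minimizing $s'$ as the shares. By the triangle inequality, the term $2\|s-s'\|_d$ pays for the extra movement.

**(ii) Encoding a half-space.** Let $Y=H^{m-1}$, of dimension $(n-1)(m-1)$. Suppose that a $\rho$-competitive algorithm exists for $m$ constraints, and make it deterministic by averaging. We use only instances with zero costs. On these, multiplying all constraint functions by a large constant and dividing the returned shares by it makes the additive constant as small as we wish. Fix $\eta>0$ and assume that the additive constant is at most $\eta$.

Let $z\in Y$ denote the algorithm's shares of the first $m-1$ resources. Let $\mathcal K\subset Y$ be a nonempty compact convex set contained in a half-space

$$
\Big\{w\in Y:\ \langle a,w\rangle=\sum_i\langle a_i,w_i\rangle\le b\Big\}.
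$$

Subtracting the same constant from all entries of $a$ does not change this functional on $Y$. We may therefore assume $a\le0$.

Choose $R$ at least as large as the absolute value of every coordinate of every point in $\mathcal K$. Present a round with

$$
X_i=[-R,R]^{m-1},\qquad f_i=0,\qquad g_i(x)=\big(x,\ \epsilon(\langle a_i,x\rangle-b/n)\big),
$$

where $\epsilon>0$ is chosen below. By (2), the algorithm's response satisfies $x_i\le z_i$ and $\sum_i\langle a_i,x_i\rangle\le b$. Since $a\le0$, it follows that $\langle a,z\rangle\le b$.

Conversely, any $w\in\mathcal K$ gives a feasible response. Take $x_i=w_i$, use $w$ for the first $m-1$ resources, and give agent $i$ the share

$$
\epsilon\big(\langle a_i,w_i\rangle-\langle a,w\rangle/n\big)
$$

of the last resource. In the $\tau$th round presented, choose $\epsilon$ so small that this last share vector has norm at most $\eta2^{-\tau}$ for all $w\in\mathcal K$. Along any sequence of such responses, the last resource has total transfer cost at most $2\eta$.

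**(iii) Chasing convex bodies.** Let $\mathcal K_1,\mathcal K_2,\dots$ be requests in $Y$. On request $\mathcal K_t$, repeat the following step while $\operatorname{dist}(z,\mathcal K_t)>\eta2^{-t}$. Choose a half-space that contains $\mathcal K_t$ and lies at distance $\operatorname{dist}(z,\mathcal K_t)$ from $z$, which exists by separation, and present the round described in (ii).

Each repetition moves $z$ by more than $\eta2^{-t}$. The offline cost of all rounds presented so far is at most $\mathrm{OPT}_t+2\eta$, where $\mathrm{OPT}_t$ is the optimal cost of chasing $\mathcal K_1,\dots,\mathcal K_t$. The algorithm is competitive, so the loop terminates. Then output a point of $\mathcal K_t$ nearest to $z$.

Passing to nearest points adds at most $2\eta$ to the total movement. The resulting chasing algorithm therefore pays at most

$$
\rho(\mathrm{OPT}_T+2\eta)+3\eta.
$$

To remove the additive term, fix $\varepsilon>0$ and stay at the origin until the first request $\mathcal K$ that excludes it. Start the simulation there, with $\eta=\varepsilon\operatorname{dist}(0,\mathcal K)\le\varepsilon\,\mathrm{OPT}_T$. The chasing algorithm is then strictly $(\rho+(2\rho+3)\varepsilon)$-competitive. Apply Fact 2 in $Y$ and let $\varepsilon\to0$ to obtain $\rho\ge c_0(n-1)(m-1)$. ∎
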